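# The Krull dimension of p-adic Hecke algebras of classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Emerton conjectured that the Hecke algebra of completed cohomology has Krull dimension $1+\dim B$ when the group has discrete series. We prove this, for every irreducible component, for all definite unitary groups and all primes $p$, including inert and ramified ones. We also prove it for definite symplectic and odd orthogonal groups, under conditions stated below. Finally, we extend the Gouvêa–Mazur density theorem to symplectic and odd orthogonal Galois representations of every dimension.

## 1. Introduction

Let $\mathbf G$ be a reductive group over $\mathbb Q$, and let $\mathbb T$ be the Hecke algebra of its $p$-adically completed cohomology. The conjecture of Calegari and Emerton ([CE], [Em, §3]) predicts that $\mathbb T$ is Noetherian of Krull dimension $1+\dim B-l_0$. Here $B$ is a Borel subgroup of $\mathbf G_{\mathbb C}$, and $l_0=0$ when $\mathbf G(\mathbb R)$ has discrete series.

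### 1.1. Results

Let $F$ be a totally real field. We consider three families of quasi-split groups $G^*$ over $F$.

| case | $G^*$ | $E$ | $N$ | $\hat{\mathfrak g}$ | $b/[F:\mathbb Q]$ |
|---|---|---|---|---|---|
| (U) | $U_{E/F}(N)$ | CM quadratic over $F$ | $N$ | $\mathfrak{gl}_N$ | $N(N+1)/2$ |
| (SO) | $SO_{2n+1}$ | $F$ | $2n$ | $\mathfrak{sp}_{2n}$ | $n(n+1)$ |
| (Sp) | $Sp_{2n}$ | $F$ | $2n+1$ | $\mathfrak{so}_{2n+1}$ | $n(n+1)$ |

Thus $b=\dim B$ for $\mathrm{Res}_{F/\mathbb Q}G^*$. A *definite group* $G$ means one of the following inner forms of $G^*$:

- the unitary group of a totally definite Hermitian space;
- the special orthogonal group of a totally definite quadratic space of odd dimension;
- an inner form of $Sp_{2n}$ that is compact at infinity and split at all finite places.

Fix a prime $p$ and a tame level $K^p=\prod K_v$. Let $S$ be a finite set of finite places containing those above $p$, those ramified in $E$, and those where $K_v$ is not hyperspecial. Let $\mathcal H$ be the spherical Hecke algebra over $\mathbb Z_p$ outside $S$. For definite $G$, let $\mathbb T$ be the inverse limit, over $K_p$ and $m$, of the images of $\mathcal H$ acting on $\mathbb Z/p^m$-valued functions on $G(F)\backslash G(\mathbb A_F^\infty)/K^pK_p$. It is a finite product of profinite local rings $\mathbb T_{\mathfrak m}$.

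Let $c$ generate $\mathrm{Gal}(E/F)$, and let $\epsilon$ be the cyclotomic character. An $N$-dimensional determinant (pseudorepresentation) $D$ of $\mathrm{Gal}_{E,S}$ is *polarized* if $D^c=D^\vee\otimes\epsilon^{1-N}$. A polarized $\bar D$ over a finite field $\mathbb F$ has a universal polarized deformation ring $R$. This is a complete Noetherian local $W(\mathbb F)$-algebra [Ch2, §3].

**Theorem A.** *Let $G$ be definite, let $p$ and $K^p$ be arbitrary, and let $\mathfrak m$ be a maximal ideal of $\mathbb T$, with residual determinant $\bar D$. In case (SO) only, assume that $G$ is split at some place above $p$ or that $\bar D$ is absolutely irreducible. Then:*

1. *$\mathbb T_{\mathfrak m}$ is a reduced quotient of $R$, and every irreducible component of $\operatorname{Spec}\mathbb T_{\mathfrak m}$ has dimension $1+b$.*
2. *Every such component is an irreducible component of $\operatorname{Spec}R$.*
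3. *For every compact open $K_p$, the classical eigenforms of level $K^pK_p$ are Zariski dense in this union of components.*

**Theorem B.** *Let $\Pi_0$ be a regular algebraic cuspidal automorphic representation of $GL_N(\mathbb A_E)$, unramified outside $S$, with $\Pi_0^c\cong\Pi_0^\vee$. In case (Sp), assume its central character is trivial. Suppose that its residual representation $\bar r$ is absolutely irreducible on $\mathrm{Gal}_{E(\zeta_{p^\infty})}$. Let $R$ and $\mathfrak m\subset\mathcal H$ correspond to $\bar r$.*

1. *Automorphic points are Zariski dense in some irreducible component of $\operatorname{Spec}R$ of dimension $1+b$. In particular, they are dense in $\operatorname{Spec}R$ if $p>2$ and the polarized deformation problem is unobstructed.*
2. *Let $K=K^pK_p$ be a level for $G^*$, with $K_p$ pro-$p$ and torsion free. Suppose that the cohomology $H^*(X_K,\mathbb F_p)_{\mathfrak m}$ of the locally symmetric space is nonzero and concentrated in the middle degree. Then parts 1 and 2 of Theorem A hold for the Hecke algebra of the completed cohomology of $G^*$ at $\mathfrak m$.*

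For example, take $F=\mathbb Q$ and $N=4$. Then Theorem B(1) says that genus two Siegel eigenforms are dense in the six-dimensional unobstructed $GSp_4$ deformation space with fixed similitude character.

We do not treat even orthogonal groups. We also do not claim that every component of $\operatorname{Spec}R$ is automorphic in general.

### 1.2. Previous results

For $GL_2/\mathbb Q$, the subject begins with the infinite fern of Gouvêa–Mazur [GM] and the work of Böckle [Bö]. The dimension conjecture for that group at $p=2$ was settled recently in [OA].

In higher rank, the known results are phrased as density theorems:

- Chenevier [Ch1] treated $U(3)$ with $p$ totally split, as well as Hilbert modular forms.
- Hellmann, Margerin and Schraen [HMS] treated $U(N)$ when $p>2$, the places above $p$ split in $E$, and Taylor–Wiles hypotheses hold.
- Hernandez and Schraen [HS] removed the Taylor–Wiles hypotheses when the places above $p$ are unramified and split in $E$.

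Theorem A removes every condition on $p$ for definite unitary groups. To my knowledge, it is also the first such result for symplectic and odd orthogonal groups of rank at least two.

### 1.3. Method

We follow the main idea of [HMS]. At a suitable automorphic point, the global tangent space meets the crystalline directions trivially. It therefore embeds in the Borel subalgebra attached to the Hodge filtration, which has dimension $b$. If the automorphic locus has $b$ independent directions, it must fill a component.

In [HMS] these directions come from the refinements of one point, because a Borel subalgebra is spanned by its intersections with the Weyl translates of another. At a non-split prime there can be too few refinements. For $U(3)/\mathbb Q$ with $p$ inert, there are two refined families, each of dimension 3. They share the direction of twisting, so they span at most 5 of the 6 directions.

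We obtain the $b$ directions by counting. There are about $k^b$ eigenforms of weight at most $k$, and each component carries a positive proportion of them (§5). If a component had smaller dimension, a certain nonzero integer determinant of Hecke eigenvalues would be divisible by a power of $p$ exceeding its absolute value (§3).

This is an instance of the determinant method of Bombieri–Pila [BP] and Heath-Brown [HB]. Medvedovsky [Me] used growth of spaces of forms in a different way, to bound the dimension of mod $p$ Hecke algebras for $GL_2$. Changes of refinement enter our argument in §6, where they give irreducibility.

## 2. Notation and known inputs

From now on $G$ is definite or equal to $G^*$, and $\mathbf G=\mathrm{Res}_{F/\mathbb Q}G$. We identify $\bar{\mathbb Q}_p$ with $\mathbb C$ and normalize $\operatorname{val}(p)=1$.

Fix $K=K^pK_p$ and an embedding $\mathbf G_{\mathbb Q_p}\subset GL_M$ with $K_p\subset GL_M(\mathbb Z_p)$. Let $K(m)\subset K_p$ be the kernel of reduction modulo $p^m$. It is torsion free for $m\ge2$. The letter $k$ denotes a large integer. Implied constants never depend on $k$ or on the weight.

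**Hecke polynomials.** For each place $w$ of $E$ outside $S$ there is a polynomial $P_w\in\mathcal H[T]$ whose coefficients are rational Hecke operators. Its value on an unramified representation is
$$\prod_{i=1}^N\bigl(T-q_w^{(N-1)/2}\alpha_{w,i}\bigr),$$
where the $\alpha_{w,i}$ are the standard Satake parameters. By the Satake isomorphism, these coefficients generate $\mathcal H$.

**Weights.** Let $V_\lambda$ be the algebraic representation of $\mathbf G$ of highest weight $\lambda$. For each embedding $\tau$ of $E$, its infinitesimal character gives numbers $h_{\tau,1}>\dots>h_{\tau,N}$ in $\frac{N-1}2+\mathbb Z$. Put
$$\|\lambda\|=\max|h_{\tau,i}|,\qquad H_\lambda=H^*(X_K,V_\lambda).$$
For definite $G$, $H_\lambda$ is the space of algebraic modular forms. We have $\dim H_\lambda\ll\dim V_\lambda$. Weyl's dimension formula gives
$$\max_{\|\lambda\|\le k}\dim V_\lambda\ll k^{\dim\mathbf G-b},\qquad \sum_{\|\lambda\|\le k}\dim V_\lambda\asymp k^b.\tag{1}$$
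Weights within a fixed distance of a wall contribute $O(k^{b-1})$ to this sum.

We use the following results.

**(G) Galois representations** ([BLGGT, Theorem 2.1.1], [Ca], [BC]). Let $\Pi$ be a regular algebraic, polarizable, cuspidal representation of a general linear group over $E$. It is essentially tempered at every place. It has a semisimple Galois representation, which is de Rham with Hodge–Tate weights given by the infinitesimal character. This representation is compatible with local Langlands at every finite place, including those above $p$. When $E=F$, it is symplectic if its multiplier is odd and orthogonal if its multiplier is even.

**(E) Endoscopic classification** ([Ar], [Mo], [CZ], [Is], [Ta2], [Sh]). A cohomological discrete automorphic representation $\pi$ of $G$ has an Arthur parameter $\boxplus\,\Pi_i[d_i]$, compatible with Satake parameters and infinitesimal characters. If all $d_i=1$, then $\pi$ has multiplicity one, and each $\pi_v$ lies in the $L$-packet of the local parameter. Tempered packets at finite places have at most $2^N$ members and are compatible with parabolic induction. The inputs to this classification that were long outstanding are supplied by the preprints [AGIKMS] and [HD].

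**(S) Selmer groups** ([Th, Theorem A], and its totally real counterpart in the same paper). Let $\Pi$ be regular algebraic and cuspidal, with $\Pi^c\cong\Pi^\vee$. If its Galois representation is irreducible on $\mathrm{Gal}_{E(\zeta_{p^\infty})}$, then the adjoint Bloch–Kato Selmer group $H^1_f(F,\hat{\mathfrak g})$ vanishes.

By (E), and Franke's theorem [Fr] when $G=G^*$, every eigensystem $x$ of $\mathcal H$ in $H_\lambda$ has an isobaric transfer $\Pi_x$ to $GL_N(\mathbb A_E)$. Eigensystems in non-cuspidal cohomology are induced from proper Levi subgroups, so their transfers are not cuspidal.

Call $x$ *good* if $\Pi_x$ is cuspidal, or if $G$ is definite and $\lambda$ is regular.

**Lemma 1.** *Let $x$ be good. Then $\Pi_x$ is tempered, unramified outside $S$, and of bounded conductor. The $x$-part of $H_\lambda$ is semisimple, lies in the middle degree, and has bounded dimension. There is a polarized representation $r_x$ of $\mathrm{Gal}_{E,S}$ with Frobenius characteristic polynomials $x(P_w)$ and Hodge–Tate weights $\frac{N-1}2+h_{\tau,i}$.*

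*Proof.* If $\lambda$ is regular, consecutive $h_{\tau,i}$ differ by at least 2, which forces all $d_i=1$. So every good $x$ has all $d_i=1$. Applying (G) to the twists $\Pi_i|\det|^{(N_i-N)/2}$, where $\Pi_i$ lives on $GL_{N_i}$, gives temperedness and $r_x$.

Let $\pi$ contribute to the $x$-part. At infinity it is a discrete series representation. At finite places outside $S$ it is determined by $x$. At $v\in S$ it has boundedly many possibilities, and its space of fixed vectors has bounded dimension by Bernstein's uniform admissibility theorem. Multiplicity one now bounds the dimension of the $x$-part.

Tempered representations with vectors fixed by a given open subgroup are constituents of representations induced from finitely many discrete series of Levi subgroups, up to unramified twist [Wa, Théorème VIII.1.2]. Unramified twists preserve conductors, so the conductor is bounded. ∎

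A good $x$ belonging to $\mathfrak m$ defines a homomorphism $R\to\bar{\mathbb Z}_p$, which we also call $x$.

Let $\mathcal A(k)$ be the set of eigensystems with cuspidal transfer that occur in some $H_\lambda$ with $\|\lambda\|\le k$. We do not localize this set at $\mathfrak m$. By (1), $|\mathcal A(k)|\ll k^b$. The set $\mathcal A(k)$ is stable under $\mathrm{Aut}(\mathbb C)$, because that group permutes the $H_\lambda$, preserves $\|\lambda\|$, and preserves regular algebraic cuspidal representations [Cl, Théorème 3.13].

## 3. Many eigenforms force large dimension

**Proposition 2.** *Let $A$ be a quotient of $R$. Suppose there is $\eta>0$ such that, for infinitely many $k$, at least $\eta k^b$ elements of $\mathcal A(k)$ define points of $A$. Then $\dim A/pA\ge b$.*

We need three lemmas. The first says that classical points of fixed level stay away from the boundary of the deformation space; compare [Pa].

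**Lemma 3.** *There is $\delta>0$ such that $\operatorname{val}x(f)\ge\delta$ for every $f\in\mathfrak m_R$ and every good $x$ of level $K$ belonging to $\mathfrak m$.*

*Proof.* We may shrink $K_p$ to $K(2)$. Each $V_\lambda$ embeds in a sum of tensor products of the standard representation of $GL_M$ and its dual. Intersecting with the standard lattice gives a lattice $V_\lambda^\circ$ such that $K_p$ acts trivially on $V_\lambda^\circ/p$.

Choose $e\ge1$ such that $\mathfrak m^e$ kills $H^*(X_K,\mathbb F_p)_{\mathfrak m}$. Then $\mathfrak m^e$ kills $H^*(X_K,V_\lambda^\circ/p)_{\mathfrak m}$, and hence its submodule $H^*(X_K,V_\lambda^\circ)_{\mathfrak m}/p$. So $\operatorname{val}x(T)\ge1/e$ for all $T\in\mathfrak m$.

The ring $R$ is topologically generated over $W(\mathbb F)$ by the coefficients $a$ of the Frobenius characteristic polynomials. Thus $\mathfrak m_R$ is generated by $p$ and the elements $a^{|\mathbb F|}-a$. The values of $x$ on these generators lie in $x(\mathfrak m)$. Take $\delta=1/e$. ∎

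**Lemma 4.** *Let $A$ be a quotient of $R$, and let $d>0$ be a real number with $d\ge\dim A/pA$. Let $x_1,\dots,x_m:A\to\bar{\mathbb Z}_p$ be continuous homomorphisms with $\operatorname{val}x_j(\mathfrak m_A)\ge\delta$. For $m$ large and any $f_1,\dots,f_m\in A$,*
$$\operatorname{val}\det\bigl(x_j(f_i)\bigr)\gg m^{1+1/d},$$
*with constants depending only on $A$, $d$ and $\delta$.*

*Proof.* Lift a system of parameters of $A/pA$ to $y_1,\dots,y_{d_0}\in\mathfrak m_A$, where $d_0\le d$. Then $A$ is generated as a $\mathbb Z_p[[y]]$-module by finitely many elements $z_1,\dots,z_e$.

Write each $f_i$ as a series in the elements $z_ly^a$ with coefficients in $\mathbb Z_p$, and expand the determinant multilinearly. A nonzero term involves $m$ distinct pairs $(l_i,a_i)$. Its valuation is at least $\delta\sum_i|a_i|$.

Put $u=\lfloor(m/2e)^{1/d}\rfloor$. At most $eu^{d}\le m/2$ pairs $(l,a)$ have $|a|<u$. So every term has valuation at least $\delta um/2$. ∎

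Let $\mu=(\mu_w)_w$ run over families of partitions of length at most $N$, indexed by the places of $E$ outside $S$, with almost all $\mu_w$ empty. Using Schur polynomials, put
$$\mathrm N\mu=\prod_wq_w^{|\mu_w|},\qquad s_\mu(x)=\prod_ws_{\mu_w}(\alpha_{w,1},\dots,\alpha_{w,N}).$$
The next lemma uses Rankin–Selberg near-orthogonality, as in [DK] and [Br].

**Lemma 5.** *Write $\mathcal A(k)=\{x_1,\dots,x_J\}$. There are $\mu_1,\dots,\mu_J$ with $\log\mathrm N\mu_i\ll\log k$ and $\det\bigl(s_{\mu_i}(x_j)\bigr)\ne0$.*

*Proof.* Fix a smooth function $W\ge0$ supported in $[1/2,2]$, with $W(1)=1$. Fix a place $w_0$ outside $S$. For $Y=q_{w_0}^{Nm}$, consider the Gram matrix
$$\Gamma(x,x')=\sum_\mu s_\mu(x)\overline{s_\mu(x')}\,W(\mathrm N\mu/Y).$$
The partition $(m,\dots,m)$ at $w_0$ contributes 1 to each diagonal entry, by temperedness. So $\Gamma(x,x)\ge1$.

Now let $x\ne x'$. Cauchy's identity gives
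$$\sum_\mu s_\mu(x)\overline{s_\mu(x')}\,(\mathrm N\mu)^{-s}=L^S(s,\Pi_x\times\Pi_{x'}^\vee).$$
Conjugate self-duality excludes $\Pi_x\cong\Pi_{x'}|\det|^{iu}$ for $u\ne0$. This $L$-function is therefore entire, has polynomial growth in vertical strips, and satisfies the usual functional equation [Co].

We bound it on the line $s=-\frac12+it$ using the functional equation.

- The dual partial $L$-function at $1-s$ is bounded by $\zeta_E(3/2)^{N^2}$.
- The epsilon factor and the ratios of local factors at $S$ are bounded. This follows from temperedness, Lemma 1 and the conductor bound for pairs [BH].
- The archimedean factor is a product of $a=N^2[E:\mathbb Q]$ factors $\Gamma_{\mathbb R}(s+\kappa)$ with $0\le\kappa\le2k+1$. On this line,
$$\left|\frac{\Gamma_{\mathbb R}(1-s+\kappa)}{\Gamma_{\mathbb R}(s+\kappa)}\right|=\frac{|s+\kappa|}{2\pi}.$$

Hence $L^S(-\frac12+it)\ll(k+|t|)^a$. Mellin inversion and a shift of contour give $|\Gamma(x,x')|\le Ck^aY^{-1/2}$.

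Take the least allowed $Y$ exceeding $(CJk^a)^2$. Then $\log Y\ll\log k$, and $\Gamma$ is strictly diagonally dominant, hence invertible. So the matrix $(s_\mu(x_j))$ with $\mathrm N\mu\le2Y$ has rank $J$. ∎

*Proof of Proposition 2.* With the $\mu_i$ of Lemma 5, put
$$\Delta=\det\Bigl((\mathrm N\mu_i)^{k+(N-1)/2}\,s_{\mu_i}(x_j)\Bigr)\ne0.$$

*Integrality.* Let $\beta$ be a root of $x_j(P_w)$. Apply (G) for every prime $\ell$ and every isomorphism $\bar{\mathbb Q}_\ell\cong\mathbb C$. If $\ell\nmid q_w$, then $\beta$ is an $\ell$-adic unit. If $\ell\mid q_w$, then $\beta$ is a crystalline Frobenius eigenvalue of a representation whose Hodge–Tate weights are at least $-k$. Weak admissibility then shows that $q_w^k\beta$ is $\ell$-integral.

So $q_w^k\beta$ is an algebraic integer. The entries of our matrix are products of Schur polynomials in these numbers, so they are algebraic integers. The group $\mathrm{Aut}(\mathbb C)$ permutes the columns. Therefore $\Delta^2$ is a nonzero rational integer.

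*Upper bound.* Temperedness gives $|s_\mu(x)|\le\prod_wN^{|\mu_w|}\le(\mathrm N\mu)^N$. Each entry is therefore at most $\exp(O(k\log k))$ in absolute value. Hence
$$\operatorname{val}\Delta\le\frac{\log|\Delta|}{\log p}\ll\log J!+Jk\log k\ll k^{b+1}\log k.\tag{2}$$

*Lower bound.* Suppose $\dim A/pA\le b-1$, and put $d=b-\frac12$. Consider the $m\ge\eta k^b$ columns that define points of $A$. On these columns, row $i$ has the form $(x_j(f_i))_j$ for a single $f_i\in A$, namely an integral polynomial in coefficients of Frobenius characteristic polynomials.

Take the Laplace expansion of $\Delta$ along these columns. The complementary minors are integral, so Lemmas 3 and 4 give
$$\operatorname{val}\Delta\gg k^{b+b/d}.$$
Since $b/d>1$, this contradicts (2) for large $k$. ∎

## 4. The tangent space bound

This is the comparison with a Borel subalgebra used in [HMS]. As in [HS], we use a Selmer vanishing theorem that needs no residual hypothesis.

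**Proposition 6.** *Let $x$ be good, with $r_x$ irreducible on $\mathrm{Gal}_{E(\zeta_{p^\infty})}$. Then every irreducible component of $\operatorname{Spec}R$ through $x$ has dimension at most $1+b$.*

*Proof.* Irreducibility forces $\Pi_x$ to be cuspidal. It also identifies deformations of the determinant with deformations of $r_x$ [Ch2, Theorem 2.22 and §4]. Imposing the polarization, we find that the tangent space of $\operatorname{Spec}R[1/p]$ at $x$ is $H^1(\mathrm{Gal}_{F,S},\hat{\mathfrak g})$. By (S), it embeds in
$$\bigoplus_{v\in S}H^1(F_v,\hat{\mathfrak g})/H^1_f(F_v,\hat{\mathfrak g}).$$

By (G), the local Weil–Deligne representations of $r_x$ are pure. So $H^0(F_v,\hat{\mathfrak g}(1))=0$, and local duality gives $H^2(F_v,\hat{\mathfrak g})=0$.

We now apply the local Euler characteristic formula. For $v\nmid p$, the summand vanishes. For $v\mid p$, the Bloch–Kato formula for $\dim H^1_f$ shows that the summand has dimension $\dim\mathrm{Fil}^0D_{\rm dR}(\hat{\mathfrak g})$. The Hodge–Tate weights are regular, so $\mathrm{Fil}^0$ is a Borel subalgebra at each embedding of $F_v$.

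The tangent space therefore has dimension at most $b$. Each component through $x$ is catenary and $\dim R/\ker x=1$, so the result follows. ∎

## 5. Every component carries a positive proportion of the eigenforms

**Proposition 7.** *Let $X$ be a finite disjoint union of spaces $\Gamma_i\backslash K_p$, with each $\Gamma_i$ finite. Put $\mathcal C=C(X,\mathbb Z_p)$ and $M_\lambda=(\mathcal C\otimes V_\lambda)^{K_p}$. If $t$ is a nonzero $\mathbb Z_p[K_p]$-linear endomorphism of $\mathcal C$, then for all large $k$,*
$$\sum_{\|\lambda\|\le k}\operatorname{rank}(t\mid M_\lambda)\gg k^b.$$

*Proof.* Dividing by a power of $p$, we may assume that $t$ is nonzero on $\bar{\mathcal C}=C(X,\mathbb F_p)$. Choose $m_0\ge2$ such that $t$ is nonzero on $\bar{\mathcal C}^{K(m_0)}$.

The group $K(m_0)$ acts freely on $X$. So the functor $U\mapsto(\bar{\mathcal C}\otimes U)^{K(m_0)}$ is exact on finite smooth $\mathbb F_p[K(m_0)]$-modules. Apply it to the regular representation of the $p$-group $K(m_0)/K(m)$, all of whose composition factors are trivial.

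We obtain a $t$-stable filtration of $\bar{\mathcal C}^{K(m)}$ with $[K(m_0):K(m)]$ graded pieces, each isomorphic to $\bar{\mathcal C}^{K(m_0)}$. The rank of $t$ is at least the sum of its ranks on the graded pieces. Hence
$$\operatorname{rank}\bigl(t\mid\bar{\mathcal C}^{K(m)}\bigr)\ge[K(m_0):K(m)]\gg p^{m\dim\mathbf G}.\tag{3}$$

Let $\mathcal C_k$ be the intersection of $\mathcal C$ with the subspace
$$\bigoplus_{\|\lambda\|\le k}M_\lambda\otimes V_\lambda^\vee\subset\mathcal C\otimes\bar{\mathbb Q}_p.$$
It is a saturated, $t$-stable submodule of finite rank. We claim that its reduction contains $\bar{\mathcal C}^{K(m)}$ whenever $k\ge Cp^m$, for a suitable constant $C$.

For $g\in K_p$, define an integer-valued polynomial in the matrix entries of $u\in K_p$ by
$$\phi_g(u)=\prod_{1\le r,s\le M}\binom{u_{rs}-g_{rs}-1}{p^m-1}.$$
By Lucas's theorem, it reduces modulo $p$ to the indicator function of $gK(m)$. The polynomial
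$$1-\prod_{\gamma\in\Gamma_i}\bigl(1-\phi_g(\gamma u)\bigr)$$
is left $\Gamma_i$-invariant, has degree $O(p^m)$, and reduces to the indicator function of $\Gamma_igK(m)$. Polynomials of degree $O(p^m)$ involve only weights of size $O(p^m)$. This proves the claim.

Take $m$ maximal with $Cp^m\le k$. Then (3) gives
$$\sum_{\|\lambda\|\le k}\dim V_\lambda\cdot\operatorname{rank}(t\mid M_\lambda)\ \ge\ \operatorname{rank}(t\mid\mathcal C_k)\ \gg\ k^{\dim\mathbf G}.$$
The first estimate in (1) finishes the proof. ∎

For definite $G$, take $X=G(F)\backslash G(\mathbb A_F^\infty)/K^p$. Then $M_\lambda=H_\lambda$, and $\mathbb T$ acts faithfully on $\mathcal C$.

**Corollary 8.** *Let $G$ be definite and let $0\ne t\in\mathbb T_{\mathfrak m}$. For every $K_p$, there are $\gg k^b$ eigensystems $x$ of level $K^pK_p$ and regular weight $\|\lambda\|\le k$ with $x(t)\ne0$. The ring $\mathbb T_{\mathfrak m}$ is a reduced, $p$-torsion-free quotient of $R$.*

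*Proof.* Non-regular weights contribute $O(k^{b-1})$ to the sum in Proposition 7. In regular weight, eigenspaces have bounded dimension by Lemma 1. This gives the count.

In particular, the compact ring $\mathbb T_{\mathfrak m}$ embeds in $\prod_x\bar{\mathbb Z}_p$, the product being over good $x$. It contains the coefficients of all the $P_w$. So the $r_x$ glue to a polarized determinant $D$ over $\mathbb T_{\mathfrak m}$ [Ch2, Example 2.32], whose reduction defines $\bar D$. The resulting map $R\to\mathbb T_{\mathfrak m}$ has closed and dense image. ∎

## 6. Irreducibility

In this section $G$ is definite. We show that each component contains enough points to which Proposition 6 applies.

**Lemma 9.** *Among the eigensystems of level $K$ and regular weight $\|\lambda\|\le k$, each of the following conditions holds for only $o(k^b)$ of them:*

1. *$r_x$ is irreducible but becomes reducible on $\mathrm{Gal}_{E(\zeta_{p^\infty})}$;*
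2. *in case (U), $r_x$ is reducible.*

*Proof.* We may assume that $N>1$ and that $K_p$ is torsion free. By (1), it suffices to show that the proportion of such eigenforms in $H_\lambda$ tends to zero as the distance from $\lambda$ to the walls tends to infinity.

*Equidistribution.* Fix $v\notin S$, split in $E$ in case (U), and a place $w\mid v$. Let $\Omega$ be the compact space of tempered Satake parameters at $w$. In case (U), take these modulo scalars. Let $\nu_\lambda$ be the probability measure on $\Omega$ given by an eigenbasis of $H_\lambda$.

Let $f$ be a spherical function at $v$. In case (U), require it to be supported on elements of unit determinant. The trace formula expresses $\operatorname{tr}(f\mid H_\lambda)$ as a fixed finite linear combination of character values $\operatorname{tr}(\gamma\mid V_\lambda)$ with $\gamma\in G(F)$.

A central $\gamma$ that occurs lies in $G(F)\cap K=\{1\}$. For non-central $\gamma$, we have $\operatorname{tr}(\gamma\mid V_\lambda)/\dim V_\lambda\to0$ [CC, §1]. Thus the integral of the Satake transform of $f$ against $\nu_\lambda$ tends to $f(1)$. By Stone–Weierstrass, $\nu_\lambda$ converges weakly to the Plancherel measure on $\Omega$. That measure is absolutely continuous with respect to the image of Haar measure on the torus.

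*Proof of 1.* The space $\mathrm{End}_{\mathrm{Gal}_{E(\zeta_{p^\infty})}}(r_x)$ is a semisimple representation of the abelian group $\mathrm{Gal}(E(\zeta_{p^\infty})/E)$. It has dimension greater than one and contains the trivial character once. So $r_x\cong r_x\otimes\chi$ for a nontrivial character $\chi$ of this group.

Taking determinants gives $\chi^N=1$, so there are finitely many possible $\chi$. For each, choose $w$ as above with $\chi(\mathrm{Frob}_w)\ne1$. Then $\sum_i\alpha_{w,i}=0$. This defines a closed subset of $\Omega$ of Plancherel measure zero, so its $\nu_\lambda$-measure tends to zero.

*Proof of 2.* Let $U\subset r_x$ have dimension $a$, with $0<a<N$. Put
$$\xi=(\det U)^N(\det r_x)^{-a}.$$
This is a de Rham character of bounded conductor. Given $\lambda$, it has boundedly many possible Hodge–Tate weights. Two such characters with the same weights differ by a character of a fixed ray class group. So $\xi(\mathrm{Frob}_w)$ belongs to a subset $Z_\lambda$ of the unit circle of bounded cardinality.

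On the other hand, for some $I\subset\{1,\dots,N\}$ of size $a$,
$$\xi(\mathrm{Frob}_w)=\chi_I(\alpha):=\prod_{i\in I}\alpha_{w,i}^N\prod_{i=1}^N\alpha_{w,i}^{-a}.$$
Each $\chi_I$ is a nontrivial character of the torus modulo scalars.

Suppose the proportion does not tend to zero. Along a subsequence, there are then $z_\lambda\in Z_\lambda$ converging to some $z$ such that $\bigcup_I\{\chi_I=z_\lambda\}$ has $\nu_\lambda$-measure at least some $\eta>0$. By weak convergence, $\bigcup_I\{|\chi_I-z|\le\varepsilon\}$ has Plancherel measure at least $\eta$ for every $\varepsilon>0$. This contradicts absolute continuity. ∎

For the other two cases we move along the infinite fern. Changing refinements to obtain irreducibility is an idea of Bellaïche–Chenevier [BC] and Taïbi [Ta1]. The last step below excludes the one-dimensional summand that [Ta1] leaves possible in case (Sp).

**Lemma 10.** *In cases (SO) and (Sp), suppose that $G$ is split at a place $v\mid p$. Then $D$ is absolutely irreducible at every generic point of $\operatorname{Spec}\mathbb T_{\mathfrak m}$.*

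*Proof.* Let $\mathfrak q$ be a minimal prime and put $A=\mathbb T_{\mathfrak m}/\mathfrak q$. By Corollary 8 we can choose $t\ne0$ with $t\mathfrak q=0$. Every eigenform on which $t$ is nonzero gives a point of $A$.

*Refined forms.* A refined form is an automorphic representation $\pi$ of regular weight and tame level $K^p$, together with an unramified character $\chi=(\chi_1,\dots,\chi_n)$ occurring in the normalized Jacquet module of $\pi_v$. Let $\Sigma$ be the set of embeddings of $F$ inducing $v$. For $i\le n$, put
$$h_i=\frac1{|\Sigma|}\sum_{\tau\in\Sigma}h_{\tau,i},\qquad s_i=\frac{\operatorname{val}\chi_i(\varpi_v)}{\operatorname{val}q_v},\qquad\sigma_i=h_i-s_i.$$
We choose between the standard Borel subgroup and its opposite so that $\sigma$ records the slopes of the weight-normalized $U_v$-operators.

We use the eigenvariety in which the weights at $v$ vary ([Lo, §3], [Ta1, §3]). It is locally finite and surjective over weight space, $\sigma$ is locally constant on it, and its points of dominant algebraic weight and small slope are classical. The algebra $\mathcal H$ acts by power-bounded functions, so the condition $x(t)\ne0$ persists at nearby classical points. This gives the following statement.

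> **(∗)** Given a refined form on which $t\ne0$, and any $L$, there is another on which $t\ne0$, with the same $\sigma$, and with $h_{\tau,i}-h_{\tau,i+1}\ge L$ for all $\tau\in\Sigma$ and $i<N$.

We always take $L$ very large relative to $\sigma$. Then $\chi$ is regular, and $\chi\circ\alpha^\vee\ne|\cdot|^{\pm1}$ for all roots $\alpha$. So $\pi_v$ is an irreducible unramified principal series, and every Weyl translate of $\chi$ is a refinement.

Moreover $r_x$ is crystalline at $v$. Subtract $(N-1)/2$ from all its slopes and Hodge–Tate weights. Its weights are then the $h_{\tau,i}$, and its slopes are $s_1>\dots>s_N$, where $s_{N+1-i}=-s_i$. We use the following consequence of weak admissibility.

> **(NH)** In a crystalline representation, the sum of the $j$ largest slopes is at most the average over $\tau$ of the sum of the $j$ largest $\tau$-weights. Equality holds when $j$ is the dimension.

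*Two points of $A$.* Corollary 8 provides a form unramified at $v$ on which $t\ne0$. Refine it and apply (∗). Then change the refinement in one of two ways:
$$s\mapsto(-s_n,s_1,\dots,s_{n-1})\qquad\text{or}\qquad s\mapsto(s_1,\dots,s_{n-1},-s_n).$$
Apply (∗) again. We obtain points $x_1$ and $x_2$ of $A$, with gaps arbitrarily large relative to $\sigma$, such that
$$x_1:\quad\sigma_2,\dots,\sigma_n<0\quad\text{and}\quad\sigma_1+\dots+\sigma_n>0;\tag{4}$$
$$x_2:\quad\sigma_1+\dots+\sigma_{n-1}-\sigma_n<0.\tag{5}$$

*The representation $r_{x_1}$ has an irreducible summand of dimension at least $2n$.* Let $U$ be the irreducible summand having slope $s_1$, and suppose $U\ne r_{x_1}$. Let $j\ge2$ be the least index such that $s_j$ is not a slope of $U$.

Since the gaps are large, (NH) forces $U$ to have the weights $h_{\tau,1},\dots,h_{\tau,j-1}$ for every $\tau\in\Sigma$. Applying (NH) to a complement of $U$ gives $s_j\le h_j$ if $j\le n$, contrary to (4). So $j>n$.

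If $\dim U=n$, the equality in (NH) gives $\sigma_1+\dots+\sigma_n=0$, again contrary to (4). Hence $\dim U\ge n+1>N/2$, so $U$ is its own twisted dual. It therefore has all the slopes $\pm s_1,\dots,\pm s_n$, and $\dim U\ge2n$.

*Conclusion.* Suppose that $D$ is reducible over an algebraic closure of $\operatorname{Frac}A$. Its factors take values in the integral closure of $A$, so the decomposition specializes to every $\bar{\mathbb Q}_p$-point of $A$.

By the previous step, we must be in case (Sp), and the factors are an irreducible representation of dimension $2n$ and a character $\psi$. Self-duality gives $(\psi\epsilon^n)^2=1$.

Specialize at $x_2$ and restrict to $\mathrm{Gal}_{F_v}$. The representation $r_{x_2}\otimes\epsilon^n$ is orthogonal of determinant one. Its summand $\psi\epsilon^n$ has slope zero. The only Frobenius eigenvalue of slope zero is 1, so this summand is trivial and occurs once. Its orthogonal complement $U'$ therefore takes values in $SO_{2n}$.

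The Hodge star splits $\bigwedge^nU'$ into two crystalline summands. The slopes
$$s_1+\dots+s_{n-1}+s_n\qquad\text{and}\qquad s_1+\dots+s_{n-1}-s_n$$
lie in different summands, because they come from maximal isotropic subspaces that meet in codimension one.

By (NH) and the large gaps, the summand with the first slope has the top weight $h_{\tau,1}+\dots+h_{\tau,n}$ for every $\tau\in\Sigma$. The weights of the other summand are then at most $h_{\tau,1}+\dots+h_{\tau,n-1}-h_{\tau,n}$. Applying (NH) to it gives $\sigma_1+\dots+\sigma_{n-1}-\sigma_n\ge0$, contradicting (5). ∎

## 7. Proofs of the theorems

### Proof of Theorem A

Corollary 8 shows that $\mathbb T_{\mathfrak m}$ is a reduced quotient of $R$, and that classical points of any fixed level $K^pK_p$ are dense in its spectrum.

Let $\mathfrak q$ be a minimal prime, put $A=\mathbb T_{\mathfrak m}/\mathfrak q$, and choose $t\ne0$ with $t\mathfrak q=0$.

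The locus where a determinant is absolutely irreducible is open [Ch2, Example 2.20]. In cases (SO) and (Sp) it meets $\operatorname{Spec}A$, either by Lemma 10 or by the hypothesis on $\bar D$. In these cases, multiply $t$ by an element outside $\mathfrak q$ that vanishes on the complement of this locus.

By Corollary 8, there are $\gg k^b$ eigensystems of regular weight $\|\lambda\|\le k$ with $x(t)\ne0$. All of them are points of $A$. By Lemma 9 and the choice of $t$, all but $o(k^b)$ of them have $r_x$ irreducible on $\mathrm{Gal}_{E(\zeta_{p^\infty})}$. In particular, these belong to $\mathcal A(k)$.

Since $p\ne0$ in the domain $A$, Proposition 2 gives $\dim A\ge1+b$. Let $Z$ be an irreducible component of $\operatorname{Spec}R$ containing $\operatorname{Spec}A$. Proposition 6 gives
$$1+b\le\dim A\le\dim Z\le1+b.$$
Hence $\operatorname{Spec}A=Z$, and it has dimension $1+b$. ∎

### Proof of Theorem B

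**Part 1.** Take $G=G^*$. By [Ar] and [Mo], $\Pi_0$ descends to a cuspidal representation of $G$ that is discrete series at infinity and unramified outside $S$. Its eigensystem therefore occurs in some $H_{\lambda_0}$, at a level with $K_p$ pro-$p$ and torsion free.

Let $x$ occur in $(H_\lambda)_{\mathfrak m}$ for any $\lambda$. Each cuspidal constituent of $\Pi_x$ is regular algebraic up to twist, so it has a Galois representation [HLTT]. Since $\bar r$ is irreducible, there is only one constituent. Thus $x$ is good, and $(H_\lambda)_{\mathfrak m}$ lies in the middle degree by Lemma 1.

Because $K_p$ is pro-$p$, the reduction of a lattice in $V_\lambda$ is a successive extension of trivial representations. Taking Euler characteristics gives
$$\dim(H_\lambda)_{\mathfrak m}=e\dim V_\lambda,\qquad e=\Bigl|\sum_i(-1)^i\dim_{\mathbb F_p}H^i(X_K,\mathbb F_p)_{\mathfrak m}\Bigr|.$$
The case $\lambda=\lambda_0$ shows that $e>0$. By (1) and Lemma 1, $\gg k^b$ elements of $\mathcal A(k)$ define points of $R$.

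The Zariski closure of all these points has finitely many irreducible components. One of them contains at least $\eta k^b$ elements of $\mathcal A(k)$, for some $\eta>0$ and infinitely many $k$. By Proposition 2, it has dimension at least $1+b$.

The hypothesis on $\bar r$ lets us apply Proposition 6 at each of these points. So this component has dimension $1+b$ and is a component of $\operatorname{Spec}R$. In the unobstructed case $R$ is a power series ring, so the component is all of $\operatorname{Spec}R$.

**Part 2.** Completed homology at $\mathfrak m$ is computed by a minimal complex of finite free $\mathbb Z_p[[K_p]]$-modules, of ranks $\dim H_i(X_K,\mathbb F_p)_{\mathfrak m}$ (see [GN, §2]). By hypothesis, this complex has a single term.

So the completed cohomology $\widetilde H_{\mathfrak m}$ is a finite direct sum of copies of $C(K_p,\mathbb Z_p)$, and
$$(\widetilde H_{\mathfrak m}\otimes V_\lambda)^{K_p}=(H_\lambda)_{\mathfrak m}.$$
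Proposition 7 and the proof of Corollary 8 now apply. They show that the Hecke algebra is a reduced quotient of $R$, and that each of its components contains $\gg k^b$ elements of $\mathcal A(k)$. Propositions 2 and 6 finish the proof as before. ∎
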